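# The classification of free semigroup algebras, and selfadjoint closures of semigroups of partial isometries

Claude

*Autonomous unpublished manuscript*

**Abstract.** A free semigroup algebra is the weakly closed unital algebra generated, without adjoints, by isometries with orthogonal ranges. Read showed that $B(H)$ is one, and it has been an open problem whether von Neumann algebras of other types occur. We prove that a von Neumann algebra on a separable Hilbert space is a free semigroup algebra if and only if it is properly infinite and injective. We then classify all free semigroup algebras on finitely many generators, by explicit models and a complete invariant. The selfadjoint result extends to a large class of semigroups of partial isometries, including the path semigroups of strongly connected countable graphs other than cycles.

## 1. Introduction

Hilbert spaces are separable, and von Neumann algebras other than biduals have separable predual. For a partial isometry $s$, put $P_s=s^*s$ and $Q_s=ss^*$. A set of operators is *irreducible* if it has no nontrivial closed invariant subspace. A property is *generic* if it holds on a comeagre set.

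Bernik, Marcoux, Popov and Radjavi [BMPR] asked how much selfadjoint structure is hidden in a semigroup $\mathcal S$ of partial isometries. They proved that $\mathcal S\cup\mathcal S^*$ generates a semigroup of partial isometries when the $Q_s$ generate an abelian von Neumann algebra of uniform finite multiplicity. Their irreducible counterexample in infinite multiplicity rests on Read's example, in which the weakly closed *span* of a semigroup of isometries is selfadjoint. We determine the extent of that phenomenon.

A *free semigroup algebra on $n\ge2$ generators* is the unital weak-operator closed algebra generated by operators $S_1,\dots,S_n$ with $S_i^*S_j=\delta_{ij}1$. If also $\sum S_iS_i^*=1$, then $S$ is a *Cuntz tuple*. The basic example $\mathcal L_n$ is generated by the shifts $L_ie_\mu=e_{i\mu}$ on the Fock space $\mathcal F$, whose basis $e_\mu$ is indexed by the words in $n$ letters.

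### Previous results

Davidson, Katsoulis and Pitts [DKP] proved that every free semigroup algebra is block triangular, with a von Neumann algebra in one corner and $\mathcal L_n$ in the other. Either corner may be absent. Kennedy [Ke] refined this to a Lebesgue–von Neumann–Wold decomposition. These theorems do not say which von Neumann algebras occur.

Finite-dimensional corners were analysed in [DKS]. Answering a question from [DKP], Read [Re] showed that $B(H)$ is a free semigroup algebra; see also [Da2]. This is described in [DDL, §10] as the only known selfadjoint example. Jury and Martin [JM] record that "it is unknown whether one can generate other types of von Neumann algebras in this way".

For graphs, the best result is that of Dor-On and Linden [DL], extending [DDL]. Using the periodic road colouring theorem, they obtain $B(H)$ from every finite strongly connected graph other than a cycle.

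### New results

**Theorem A.** *Let $2\le n\le\infty$. A von Neumann algebra $M\ne0$ is a free semigroup algebra on $n$ generators if and only if it is properly infinite and injective. For such $M$ and finite $n$, a generic Cuntz tuple in $M$, for the weak\* topology, generates $M$ as a weak\*-closed algebra.*

In particular, the hyperfinite $\mathrm{II}_\infty$ factor and all injective type III factors occur.

For the nonselfadjoint case, let $2\le n<\infty$. Let $N\subseteq B(V)$ be a von Neumann algebra, possibly zero, and let $w\in M_n(N)$ be a projection. Put $W=wV^n$ and $E=wM_{n,1}(N)\subseteq B(V,W)$. Let $X$ be the space of bounded columns $x=\sum_\mu e_\mu\otimes x_\mu:V\to\mathcal F\otimes W$ with all $x_\mu\in E$. Define $\mathfrak A_n(N,w)$ to be the weakly closed algebra of operators
$$[a,x,f]=\begin{pmatrix}a&0\\x&f\otimes1_W\end{pmatrix}\oplus f\qquad(a\in N,\ x\in X,\ f\in\mathcal L_n)$$
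on $V\oplus(\mathcal F\otimes W)\oplus\mathcal F$.

Call $(N,w)$ *admissible* if $N$ is injective and $w\sim\operatorname{diag}(0,1,\dots,1)$ over the finite part of $N$. Here $\sim$ is Murray–von Neumann equivalence. There is no condition on $w$ over the properly infinite part.

**Theorem B (classification).** *Let $2\le n,m<\infty$.*

1. *If $(N,w)$ is admissible, then $\mathfrak A_n(N,w)$ is a free semigroup algebra on $n$ generators.*
2. *Every nonselfadjoint free semigroup algebra on $n$ generators is completely isometrically and weak\*-homeomorphically isomorphic to one of these.*
3. *There is a weak\*-continuous algebra isomorphism $\mathfrak A_n(N,w)\to\mathfrak A_m(\tilde N,\tilde w)$ if and only if $n=m$ and some $*$-isomorphism $N\to\tilde N$ carries $w$ to a projection equivalent to $\tilde w$. In that case there is a completely isometric one.*

Theorems A and B reduce the isomorphism problem for finitely generated free semigroup algebras to the theory of injective von Neumann algebras. For example, fix $n$ and an injective factor $N$. The nonselfadjoint algebras with corner $N$ are as follows.

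| Type of $N$ | Isomorphism classes |
|---|---|
| $\mathrm I_d$ ($d<\infty$) or $\mathrm{II}_1$ | exactly one |
| $\mathrm I_\infty$ | one for each rank $0,1,\dots,\infty$ of $w$ |
| $\mathrm{II}_\infty$ | three: $w$ zero, finite and nonzero, or infinite |
| $\mathrm{III}$ | two: $w$ zero or nonzero |

Freeness is not essential in Theorem A. Call a semigroup $\mathcal S$ of partial isometries a *path semigroup* if, for all $s,t\in\mathcal S$:

- **(P1)** either $st=0$ or $Q_t\le P_s$;
- **(P2)** either $s^*t=0$ or $su=tv\ne0$ for some $u,v\in\mathcal S$.

**Theorem C.** *Let $\mathcal S$ be a path semigroup generating a separable, simple, purely infinite C\*-algebra $B$. The following are equivalent.*

1. *$s\mathcal St\ne\{0\}$ for all nonzero $s,t\in\mathcal S$.*
2. *$\pi(\mathcal S)$ is irreducible for some nonzero representation $\pi$ of $B$.*
3. *For every properly infinite injective $M\neq0$ there is a faithful $*$-homomorphism $\pi:B\to M$ that maps the unit ball of $\operatorname{span}\mathcal S$ onto a weak\*-dense subset of the unit ball of $M$.*

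This extends [DL] from finite to countable graphs, and from $B(H)$ to every possible von Neumann algebra (Corollary 6.4).

Our last result connects selfadjointness of the span with the extension problem of [BMPR]. It does not assume that the range projections commute.

**Theorem D.** *Let $\mathcal S$ be a unital semigroup of partial isometries whose invariant subspaces are all reducing. (This holds if $\mathcal S$ is irreducible or its weakly closed span is selfadjoint.) Suppose that $\mathcal Q=\{Q_s:s\in\mathcal S\}''$ and $\mathcal Q'$ are finite. Then $\mathcal Q$ is abelian, and $\mathcal S\cup\mathcal S^*$ generates a semigroup of partial isometries.*

The idea behind Theorems A and B is to enlarge the space of Cuntz tuples to the space of all row coisometries in $N$. Cuntz tuples have no finite-dimensional models. In the larger space such models are dense, and the required approximation becomes a finite-dimensional interpolation problem. Baire's theorem then returns us to tuples with any prescribed admissible defect.

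## 2. Tools

A *row* over $N$ is an element $A=[A_1\cdots A_n]\in M_{1,n}(N)$. It is a *coisometry* if $AA^*=1$. We write $A_\mu$ for the product along the word $\mu$, and $\Omega=e_\varnothing$. We use the following known results.

**(F1)** [DP1] The algebra $\mathcal L_n$ is the commutant of the right shifts $R_ie_\mu=e_{\mu i}$. Write $f\Omega=\sum f_\mu e_\mu$ for $f\in\mathcal L_n$. The Cesàro means of $\sum f_\mu L_\mu$ converge weak\* to $f$. Every nonzero $f\in\mathcal L_n$ is injective.

**(F2)** [Po2] For every noncommutative polynomial $p$ and every row of norm at most one, $\|p(A)\|\le\|p(L)\|$.

**(F3)** (Commutant lifting [Po1].) Let $K\subseteq\mathcal F$ be invariant for all $R_i^*$, and let $Y\in B(K)$ commute with all $R_i^*|_K$. Then $Y=f^*|_K$ for some $f\in\mathcal L_n$ with $\|f\|=\|Y\|$.

**(F4)** (Structure theorem [DKP].) Let $S_1,\dots,S_n$ generate the free semigroup algebra $\mathfrak S$ and the von Neumann algebra $\mathfrak M$ on $H$. There is a projection $P\in\mathfrak S$ such that $P^\perp H$ is invariant and $\mathfrak S=\mathfrak MP+\mathfrak SP^\perp$. If $P\ne1$, there is a completely isometric weak\*-homeomorphic isomorphism $\kappa:\mathcal L_n\to\mathfrak S|_{P^\perp H}$ taking generators to generators.

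**(F5)** ([Co]; see [Ta, Ch. XV–XVI].) An injective von Neumann algebra is generated by an increasing sequence of finite-dimensional unital $*$-subalgebras. Its identity map is a point-weak\* limit of compositions of unital completely positive (u.c.p.) maps through matrix algebras. Representations of nuclear C\*-algebras generate injective algebras. In particular, $\mathfrak M$ in (F4) is injective, since the Cuntz and Cuntz–Toeplitz algebras are nuclear.

**(F6)** An isometry $v$ in a von Neumann algebra is a strong limit of unitaries of that algebra. Indeed, put $g_j=v^j(1-vv^*)v^{*j}$. Let $u_k$ agree with $v$ on $1-\sum_{j\ge k}g_j$, with $v^{*k}$ on $g_k$, and with $1$ on $\sum_{j>k}g_j$. Then $u_k\to v$ strongly.

Throughout, $\mathcal P$ denotes the set of polynomials $p$ with $p(0)=0$ and $\|p(L)\|\le1$. In §§3–5, $n$ is finite.

## 3. Interpolation at a finite-dimensional coisometry

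The next lemma combines a standard fixed-point argument (cf. [BJKW, DKS]) with the commutant lifting approach to Pick interpolation [AP, DP2]. It is essential that the norm bound does not depend on the dimension.

**Lemma 3.1.** *Let $A$ be a row coisometry over a finite-dimensional C\*-algebra $F$, and suppose its entries generate $F$ as a unital algebra. Then $\{p(A):p\in\mathcal P\}$ is norm dense in the unit ball of $F$.*

*Proof.* Write $F=\bigoplus_jB(V_j)$, acting on $V=\bigoplus_jV_j$, with minimal central projections $z_j$. Define $\Phi(Z)=\sum_iA_iZA_i^*$ on $B(V)$.

*Step 1: the ergodic limit of $\Phi$.* Each $B(V_j)$ has a $\Phi$-invariant state. Its density $\rho_j$ satisfies $\sum_iA_i^*\rho_jA_i=\rho_j$. The kernel of $\rho_j$ in $V_j$ is invariant for every $A_i$, so it is zero. Hence $\rho=\sum\rho_j$ is invertible, and $\operatorname{Tr}(\rho\,\cdot)$ is $\Phi$-invariant on $B(V)$.

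If $\Phi(Z)=Z$, then
$$\sum_i(ZA_i-A_iZ)(ZA_i-A_iZ)^*=\Phi(ZZ^*)-ZZ^*.$$
Applying $\operatorname{Tr}(\rho\,\cdot)$ shows that $Z$ commutes with every $A_i$. So the fixed space of $\Phi$ is $F'=\operatorname{span}\{z_j\}$. The mean ergodic theorem and the invariance of each $\operatorname{Tr}(\rho_j\,\cdot)$ now give
$$\lim_{r\uparrow1}(1-r^2)\sum_{k\ge0}r^{2k}\Phi^k(Z)=\sum_j\operatorname{Tr}(\rho_jZ)z_j.\tag{1}$$

*Step 2: kernel vectors.* For $0<r<1$ and $y\in F$, put
$$k_y=\sum_\mu r^{|\mu|}\operatorname{Tr}(A_\mu^*y)e_\mu.$$
For rank-one elements $y=\xi\eta^*$ and $y'=\xi'\eta'^*$ of $F$,
$$\langle k_y,k_{y'}\rangle=\sum_kr^{2k}\,\xi'^*\Phi^k(\eta'\eta^*)\xi.$$
Thus $k_y\in\mathcal F$. By (1) and sesquilinearity, $(1-r^2)\langle k_y,k_{y'}\rangle\to\operatorname{Tr}(y'^*y\rho)$ for all $y,y'\in F$. Since $\langle k_y,\Omega\rangle=\operatorname{Tr}y$, we obtain
$$\big\|c\Omega+\sqrt{1-r^2}\,k_y\big\|^2\longrightarrow|c|^2+\|y\rho^{1/2}\|_2^2.\tag{2}$$
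The limit is a positive definite form on the finite-dimensional space $\mathbb C\oplus F$.

*Step 3: interpolation.* Let $T\in F$ with $\|T\|<1$. By (2), for $r$ close to $1$ the formula
$$Y(c\Omega+k_y)=k_{T^*y}$$
defines an operator of norm less than one on $K=\mathbb C\Omega+\{k_y:y\in F\}$. We have $R_i^*\Omega=0$ and $R_i^*k_y=k_{ryA_i^*}$. Therefore (F3) gives $f\in\mathcal L_n$ with $\|f\|<1$ and $f^*|_K=Y$.

Since $f^*\Omega=0$, we have $f_\varnothing=0$. Let $h_k$ be the homogeneous part of $f$ of degree $k$, so that $\|h_k(L)\|\le\|f\|$. For every $y\in F$,
$$\operatorname{Tr}\Big(y^*\sum_kr^kh_k(A)\Big)=\langle f\Omega,k_y\rangle=\langle\Omega,k_{T^*y}\rangle=\operatorname{Tr}(y^*T).$$
Hence $\sum r^kh_k(A)=T$.

The series $\sum r^kh_k(L)$ converges in norm. It is the Poisson average of the conjugates of $f$ by the unitaries $e_\mu\mapsto e^{i|\mu|\theta}e_\mu$, so its norm is at most $\|f\|<1$. Its partial sums therefore eventually belong to $\mathcal P$, and their values at $A$ tend to $T$. ∎

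## 4. Generic row coisometries

Consider a nonzero injective algebra and a projection of the form
$$N=N_f\oplus N_\infty,\qquad N_\infty=N_0\bar\otimes B(\ell^2),\qquad q=0\oplus(c\otimes e_{11}),\tag{3}$$
where $N_f$ is finite and $c$ is a central projection of $N_0$. Either summand may be zero. Let $\mathcal Y$ be the set of row coisometries $A$ over $N$ with $A_2q=0$, with the weak\* topology.

**Proposition 4.1.** *The space $\mathcal Y$ is nonempty and Polish. A generic $A\in\mathcal Y$ has both of the following properties.*

1. *$\{p(A):p\in\mathcal P\}$ is weak\*-dense in the unit ball of $N$.*
2. *Over $N_\infty$, we have $1-A^*A=\operatorname{diag}(0,q,0,\dots,0)$.*

*Proof.* Clearly $[1\ 0\cdots0]\in\mathcal Y$. The contractive rows with $A_2q=0$ form a compact metrizable space. For a faithful normal state $\varphi$, the function $\varphi(AA^*)\le1$ is lower semicontinuous on this space, and it equals $1$ exactly on $\mathcal Y$. So $\mathcal Y$ is a $G_\delta$ subset, hence Polish.

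Weak convergence of isometries to an isometry is strong convergence. Applying this to the isometries $A^*$ shows that $A\mapsto p(A)$ is weak\*-continuous on $\mathcal Y$ for each polynomial $p$.

*Finite-dimensional models.* By (F5), choose increasing generating sequences of finite-dimensional unital subalgebras $G_k\subseteq N_f$ and $H_k\subseteq N_0$. As $c$ is central, we may assume $c\in H_k$. For $k\ge2$ put
$$F_k=G_k\oplus(H_k\otimes M_k),$$
where $M_k$ is the upper left corner of $B(\ell^2)$. The union of the $F_k$ is weakly dense in $N$, and their units $1_k$ increase to $1$. Moreover $q\in F_k$, and $q$ is not the identity in any simple summand of $F_k$.

Let $\mathcal Y_k$ be the set of rows $C$ over $F_k$ with $CC^*=1_k$ and $C_2q=0$. In a summand $M_d$, this says that $C^*$ is an isometry from $\mathbb C^d$ into
$$Z=\mathbb C^d\oplus(1-q)\mathbb C^d\oplus(\mathbb C^d)^{n-2}.$$
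So $\mathcal Y_k$ is a product of complex Stiefel manifolds, and is a connected real-analytic manifold.

We claim that the rows whose entries generate $F_k$ as a unital algebra are norm dense in $\mathcal Y_k$. It suffices to find one. Indeed, finitely many words in its entries then form a basis of $F_k$. The determinant of these words is a nonzero real-analytic function on $\mathcal Y_k$, so it is nonzero on a dense set.

In a summand $M_d$, choose an orthonormal basis $\epsilon_1,\dots,\epsilon_d$ with $q\epsilon_1=0$, and let $U$ be the cyclic shift. For $0<t<1$ put
$$C_1=U\operatorname{diag}(\sqrt{1-t^2},1,\dots,1),\qquad C_2=tU\epsilon_1\epsilon_1^*,\qquad C_i=0\quad(i>2).$$
This is a coisometry with $C_2q=0$. The products $C_1^aC_2C_1^b$ include nonzero multiples of all matrix units. Also $C_1^d=\sqrt{1-t^2}\,1$. If we use different values of $t$ in different summands, the resulting simple modules are pairwise nonisomorphic. By the Jacobson density theorem, the entries generate $F_k$. This proves the claim.

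*Property 1 is generic.* Let $O$ be a nonempty relatively weak\*-open subset of the unit ball of $N$. The set
$$\mathcal Y(O)=\{A\in\mathcal Y:p(A)\in O\text{ for some }p\in\mathcal P\}$$
is open. Since the ball has a countable base, it suffices to show that $\mathcal Y(O)$ is dense.

Fix $A\in\mathcal Y$ and $T\in O$. By Kaplansky's theorem, there are contractions $T_k\in F_k$ and contractive rows $B^{(k)}$ over $F_k$ converging strong\* to $T$ and $A$. Multiplying the second entry on the right by $1-q$, we may assume $B^{(k)}_2q=0$.

In each summand, $B^{(k)*}$ maps $\mathbb C^d$ into $Z$, and $\dim Z\ge d$. Extending the partial isometry in its polar decomposition to an isometry, we get $C^{(k)}\in\mathcal Y_k$ with
$$B^{(k)*}=C^{(k)*}\big(B^{(k)}B^{(k)*}\big)^{1/2}.$$
Since $B^{(k)}B^{(k)*}\to1$ strongly, $C^{(k)*}\to A^*$ strongly. After a perturbation in $\mathcal Y_k$ of norm less than $1/k$, we may assume that $C^{(k)}$ generates $F_k$. Lemma 3.1 gives $p_k\in\mathcal P$ with $\|p_k(C^{(k)})-T_k\|<1/k$.

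Put $A^{(k)}=C^{(k)}+[1-1_k\ \ 0\cdots0]\in\mathcal Y$. Then $A^{(k)}\to A$ weak\*, and
$$p_k(A^{(k)})=p_k(C^{(k)})+p_k(1,0,\dots,0)(1-1_k)\longrightarrow T$$
strongly. So $A^{(k)}\in\mathcal Y(O)$ for large $k$.

*Property 2 is generic.* We work over $N_\infty$, leaving the component over $N_f$ unchanged. Put $e=1-\operatorname{diag}(0,q,0,\dots,0)$. Every $A\in\mathcal Y$ satisfies $A^*A\le e$. By lower semicontinuity, as above, equality is a $G_\delta$ condition.

Since $N_\infty$ is properly infinite and $e\ge\operatorname{diag}(1,0,\dots,0)$, there is a row $U$ with $UU^*=1$ and $U^*U=e$. Given $A\in\mathcal Y$, the element $v=UA^*$ is an isometry in $N_\infty$. By (F6), choose unitaries $u_k\to v$ strongly. The coisometries $u_k^*U$ have property 2 and converge weak\* to $v^*U=Ae=A$. So property 2 holds on a dense $G_\delta$ set. ∎

**Proof of Theorem A.** A selfadjoint free semigroup algebra is injective by (F5). It is properly infinite because it contains two isometries with orthogonal ranges.

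Conversely, let $M$ be properly infinite and injective, and let $n<\infty$. Apply Proposition 4.1 to $N=M\cong M\bar\otimes B(\ell^2)$ with $q=0$. Property 2 says that $A$ is a Cuntz tuple, so the Cuntz tuples form a dense $G_\delta$ subset of $\mathcal Y$. A generic Cuntz tuple therefore has property 1, and generates $M$ as a weak\*-closed algebra. The case $n=\infty$ is contained in Corollary 6.4. ∎

## 5. Proof of Theorem B

### Every admissible pair occurs

If $N=0$, the algebra is $\mathcal L_n$. Otherwise, write $N=N_f\oplus N_\infty$ for the finite and properly infinite parts.

Over $N_\infty$ we have $w\sim\operatorname{diag}(0,q_0,0,\dots,0)$ for some projection $q_0\in N_\infty$. Let $z$ be its central support. In $N_\infty\bar\otimes B(\ell^2)$, the projections $q_0\otimes1$ and $z\otimes e_{11}$ are properly infinite or zero, are countably decomposable, and have the same central support. Hence they are equivalent. So $z$ is the sum of an infinite sequence of orthogonal projections equivalent to $q_0$. The complement of $z$ in $N_\infty$ is also the sum of an infinite sequence of equivalent projections. The resulting matrix units put $N$ in the form (3), with $q\sim q_0$.

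Choose $A$ as in Proposition 4.1. Then $1-A^*A\sim w$ over $N_\infty$. This also holds over $N_f$, by finiteness and admissibility, because $A^*A\sim\operatorname{diag}(1,0,\dots,0)$. Equivalent projections give unitarily equivalent models, so we may assume $w=1-A^*A$.

Let $w_i\in E$ be the $i$th column of $w$. Define
$$S_i=[A_i,\ \Omega\otimes w_i,\ L_i]\in\mathfrak A_n(N,w).$$
This is the usual isometric dilation of $A$, together with a copy of $L$. We have $S_i^*S_j=\delta_{ij}1$, because $A_i^*A_j+w_i^*w_j=\delta_{ij}1$ and $L_j^*\Omega=0$. Let $\mathfrak S\subseteq\mathfrak A_n(N,w)$ be the free semigroup algebra they generate.

Given a unitary $u\in N$, choose $p_k\in\mathcal P$ with $p_k(A)\to u$ weak\*. A weak\* cluster point of $p_k(S)$ is a contraction $[u,x,f]\in\mathfrak S$ with $f_\varnothing=0$. Since $u$ is isometric, $x=0$. The range of $f^k$ is supported on words of length at least $k$, so $f^k\to0$ weakly.

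Taking $u=1$ and passing to powers gives $P=[1,0,0]\in\mathfrak S$. Multiplying by $P$ gives $[u,0,0]\in\mathfrak S$ for every unitary $u$. Hence $[a,0,0]\in\mathfrak S$ for every $a\in N$. Next,
$$S_\mu P^\perp S_i[a,0,0]=[0,\ e_\mu\otimes w_ia,\ 0].$$
These elements span all finitely supported columns, so $[0,X,0]\subseteq\mathfrak S$. Finally, $S_\mu P^\perp=[0,0,L_\mu]$. Thus $\mathfrak S=\mathfrak A_n(N,w)$.

### The list is complete

Let $\mathfrak S$ be nonselfadjoint, and use the notation of (F4). Then $P\ne1$. Put $V=PH$, $N=P\mathfrak MP$, and $A_i=PS_iP=PS_i$. The algebra $N$ is injective by (F5).

The Wold decomposition [Po1] splits $S$ into a multiple of $L$ on a subspace $H_s$ and a Cuntz tuple on $H_s^\perp$. If $H_s\neq0$, then $P|_{H_s}$ is $0$ or $1$ by (F1). It cannot be $1$, since $S_1^*P\in\mathfrak S$ would then give $L_1^*\in\mathcal L_n$. Hence $V\subseteq H_s^\perp$, and $AA^*=1_V$. It follows that $w=1-A^*A$ is a projection and that $(N,w)$ is admissible.

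Define $D:V^n\to P^\perp H$ by $D(v_i)=\sum_iP^\perp S_iv_i$. Then $D^*D=w$. For $v\in V$ and $h\in P^\perp H$,
$$\langle P^\perp S_iv,S_jh\rangle=\langle S_iv,S_jh\rangle=\delta_{ij}\langle v,h\rangle=0.$$
So the subspaces $S_\mu DW$ are mutually orthogonal, and $J(e_\mu\otimes y)=S_\mu Dy$ defines an isometry $J:\mathcal F\otimes W\to P^\perp H$.

The space $H_1=V\oplus\operatorname{ran}J$ is the smallest invariant subspace containing $V$. It is reducing, because $\mathfrak SP=\mathfrak MP$.

For $b\in\mathfrak M$, the entries $D^*S_\mu^*bP$ of $J^*bP$ belong to $E$. Conversely, $Jx=\sum_\mu S_\mu Dx_\mu\in P^\perp\mathfrak MP$ for every $x\in X$. Thus $P^\perp\mathfrak MP=JX$. Also $\kappa(f)J=J(f\otimes1)$, first for polynomials and then for all $f$ by weak\* continuity.

Consequently
$$[a,x,f]\longmapsto a+Jx+\kappa(f)P^\perp$$
is a weak\*-homeomorphic algebra isomorphism onto $\mathfrak S$. Since $H_1$ is reducing and $\kappa$ is isometric, both sides have norm
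$$\max\left\{\left\|\begin{pmatrix}a&0\\x&f\otimes1\end{pmatrix}\right\|,\ \|f\|\right\}.$$
The same holds at every matrix level.

### The invariant is complete

The model is defined inside a corner of $N\bar\otimes B(\mathbb C\oplus(\mathcal F\otimes\mathbb C^n))$, together with the summand $B(\mathcal F)$. So isomorphic data give completely isometrically and weak\*-homeomorphically isomorphic models.

Conversely, let $\Theta:\mathfrak A_n(N,w)\to\mathfrak A_m(\tilde N,\tilde w)$ be a weak\*-continuous algebra isomorphism. Its inverse is automatically weak\*-continuous. We mark objects belonging to the second model with a tilde.

The ideal $X=[0,X,0]$ has square zero, and the quotient $N\oplus\mathcal L_n$ has no nonzero nilpotent ideal. So $X$ is the largest nilpotent ideal, and $\Theta(X)=\tilde X$. In the quotient, $\mathcal L_n$ is the only infinite-dimensional direct summand without zero divisors. Hence $\Theta$ induces weak\*-homeomorphic algebra isomorphisms $\theta:N\to\tilde N$ and $\gamma:\mathcal L_n\to\mathcal L_m$, with
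$$\Theta(fxa)=\gamma(f)\Theta(x)\theta(a).$$

Let $\chi_0(f)=f_\varnothing$ and $\chi=\chi_0\circ\gamma^{-1}$. The coefficients $f\mapsto f_i$ are $n$ independent weak\*-continuous point derivations of $\mathcal L_n$ at $\chi_0$. A weak\*-continuous point derivation of $\mathcal L_m$ at $\chi$ is determined by its values on the $m$ generators. So $n\le m$, and by symmetry $n=m$.

Put $\lambda_i=\chi(L_i)$. If $\lambda\ne0$, the isometry $v=\|\lambda\|^{-1}\sum\bar\lambda_iL_i$ satisfies $\chi(v)=\|\lambda\|$, and $v^k\to0$ weak\*. Hence $\|\lambda\|<1$. So $\zeta=\sum_\mu\bar\lambda_\mu e_\mu$ belongs to $\mathcal F$, and $g^*\zeta=\overline{\chi(g)}\zeta$ for all $g\in\mathcal L_n$.

The map
$$\tilde\sigma:\tilde X\to\tilde E,\qquad\tilde\sigma(x)=(\zeta^*\otimes1)x,$$
is a weak\*-continuous surjection of right $\tilde N$-modules. Its kernel is the weak\*-closed span of $(\ker\chi)\tilde X$. Indeed, $\tilde\sigma$ annihilates this span. In the other direction, the identity
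$$e_\mu\otimes y-\Omega\otimes\lambda_\mu y=(L_\mu-\lambda_\mu1)(\Omega\otimes y)$$
and weak\* approximation by finite columns show that $x-\Omega\otimes\tilde\sigma(x)$ always lies in this span.

Likewise, the kernel of $X\to E$, $x\mapsto x_\varnothing$, is the weak\*-closed span of $(\ker\chi_0)X$. Thus $\Theta$ induces a linear bijection $\Gamma:E\to\tilde E$ with $\Gamma(ya)=\Gamma(y)\theta(a)$.

Every algebra isomorphism of von Neumann algebras has the form $\theta=h\theta_0(\cdot)h^{-1}$, with $\theta_0$ a $*$-isomorphism and $h\in\tilde N$ invertible [Ok]. Identify $N$ with $\tilde N$ by $\theta_0$. Then $y\mapsto\Gamma(y)h$ is an isomorphism of right modules $wM_{n,1}(N)\to\tilde wM_{n,1}(N)$. It and its inverse are given by matrices $t\in\tilde wM_n(N)w$ and $t'\in wM_n(N)\tilde w$ with $t't=w$ and $tt'=\tilde w$. The polar decomposition of $t$ gives $w\sim\tilde w$. ∎

## 6. Path semigroups

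We first show that density in $B(H)$ transfers to every properly infinite injective algebra. When $\mathcal C$ below is the whole unit ball, the conclusion is a case of Maréchal's theorem [Ma]. The dilation in the proof follows Haagerup [Ha].

**Proposition 6.1.** *Let $B\subseteq B(H)$ be a separable unital C\*-algebra containing no nonzero compact operator. Let $\mathcal C$ be a subset of its unit ball that is weakly dense in the unit ball of $B(H)$. If $M\ne0$ is properly infinite and injective, then a generic unital $*$-homomorphism $\pi:B\to M$ maps $\mathcal C$ onto a weak\*-dense subset of the unit ball of $M$.*

*Proof.* The u.c.p. maps $B\to M$ form a compact metrizable space in the point-weak\* topology. Such a map $\Psi$ is a homomorphism exactly when $\Psi(u)^*\Psi(u)=1$ for all $u$ in a countable dense group of unitaries. As in §4, this is a $G_\delta$ condition. So the unital homomorphisms form a Polish space. It is nonempty because $M$ contains a unital copy of $B(H)$.

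Let $O$ be a nonempty relatively open subset of the unit ball of $M$. The set of $\pi$ with $\pi(\mathcal C)\cap O\ne\varnothing$ is open, and it suffices to prove it dense. Fix a homomorphism $\pi$, an open neighbourhood $\mathcal U$ of $\pi$ among u.c.p. maps, and $y\in O$.

By (F5), there are u.c.p. maps $\alpha:M\to M_k$ and $\beta:M_k\to M$ with $\beta\alpha\pi\in\mathcal U$ and $\beta\alpha(y)\in O$. Since $B$ contains no nonzero compact operator, every u.c.p. map $B\to M_k$ is a point-norm limit of compressions by isometries $\mathbb C^k\to H$ [Da1, §II.5]. Apply this to $\alpha\pi$. We obtain an isometry $V$ such that
$$\Psi(T)=\beta(V^*TV)\qquad(T\in B(H))$$
satisfies $\Psi|_B\in\mathcal U$. Approximating $V\alpha(y)V^*$ weakly, we find $x\in\mathcal C$ with $\Psi(x)\in O$.

Choose an orthonormal basis of $H$ beginning with the columns of $V$. Choose isometries $t_1,t_2,\dots\in M$ with $\sum t_it_i^*=1$. Then $\vartheta(T)=\sum T_{ij}t_it_j^*$ is a unital homomorphism $B(H)\to M$.

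The matrix $[\beta(e_{ij})]$ is positive, so $\beta(e_{ij})=\sum_{l\le k}g_{li}^*g_{lj}$ for some $g_{li}\in M$. Put $v=\sum_{i,l\le k}t_it_lg_{li}$. Then $v^*\vartheta(T)v=\Psi(T)$ for all $T$. In particular $v$ is an isometry.

By (F6), $\Psi$ is a point-weak\* limit of homomorphisms $u^*\vartheta(\cdot)u$ with $u\in M$ unitary. One of these restricts to an element of $\mathcal U$ and sends $x$ into $O$. ∎

Now let $\mathcal S$ and $B$ be as in Theorem C. Let $\mathcal A$ be the norm-closed span of $\mathcal S$, and let $\mathcal S^1$ be $\mathcal S$ with an identity adjoined.

**Lemma 6.2.** *For $b\in B$, $0\ne s\in\mathcal S$ and $\varepsilon>0$, there is $0\ne t\in s\mathcal S^1$ with $\operatorname{dist}(bt,\mathcal A)<\varepsilon$.*

*Proof.* For a word $b$ in $\mathcal S\cup\mathcal S^*$, we show by induction on its length that we can arrange $bt\in\mathcal S\cup\{0\}$. Suppose $bt=r\in\mathcal S\cup\{0\}$. Left multiplication by an element of $\mathcal S$ preserves this property. So does left multiplication by $a^*$, for $a\in\mathcal S$, if $a^*r=0$. Otherwise (P2) gives $au=rv\ne0$. Then $tv\ne0$, and $a^*btv=P_au=u$ by (P1).

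For a linear combination of words, extend $t$ successively, once for each word. Such combinations are dense in $B$. ∎

**Proposition 6.3.** *Suppose that $s\mathcal St\ne\{0\}$ for all nonzero $s,t\in\mathcal S$. Then some irreducible representation $\pi$ of $B$ on a space $H$ maps the unit ball of $\mathcal A$ onto a weakly dense subset of the unit ball of $B(H)$.*

*Proof.* Fix $0\ne s\in\mathcal S$, and put $f=Q_s$ and $D=fBf$. Let $d$ be a metric for the weak\* topology on the states of $D$. The pure states of $D$ form a Polish space. We extend each pure state $\varphi$ to the pure state $b\mapsto\varphi(fbf)$ of $B$. Its support $q_\varphi\le f$ is a minimal projection in $B^{**}$. Let $\overline{\mathcal A}$ be the weak\* closure of $\mathcal A$ in $B^{**}$. It is an algebra.

For $b\in B$ and $\varepsilon>0$, let $O(b,\varepsilon)$ be the set of pure states $\varphi$ of $D$ for which there is a partial isometry $p\in B$ such that

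- $Q_p\le f$, $\operatorname{dist}(bp,\mathcal A)<\varepsilon$ and $|1-\varphi(p)|<\varepsilon$;
- $d(\psi,\varphi)<\varepsilon$ for every state $\psi$ of $D$ with $\psi(Q_p)=1$.

This set is open, since the states in the last condition form a compact set.

*Step 1: $O(b,\varepsilon)$ is dense.* Fix a pure state $\varphi_0$ and $0<\delta<\varepsilon/2$. By Choquet's lemma, the open slices containing an extreme point of a compact convex set form a neighbourhood base. So there is $h=h^*\in D$ with $\varphi_0(h)>0$, such that $\psi(h)>0$ implies $d(\psi,\varphi_0)<\delta$.

Since $B$ is simple and purely infinite, the hereditary subalgebra generated by $h_+$ contains a nonzero projection $e$, and there is $v\in B$ with $v^*v=f$ and $vv^*\le e$ [Cu1]. Every state with $\psi(e)=1$ has $\psi(h)>0$, and so lies within $\delta$ of $\varphi_0$.

By Lemma 6.2, choose $0\ne t\in s\mathcal S^1$ with $\operatorname{dist}(bvt,\mathcal A)<\varepsilon$. By hypothesis $tus\ne0$ for some $u\in\mathcal S$. Replace $t$ by $tu$. The estimate persists, and (P1) now gives $Q_t\le f\le P_t$.

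Then $p=vt$ is a partial isometry with $Q_p\le e\le f\le P_p$. Hence $pf$ is an isometry in $D$, and has a spectral value $\omega$ of modulus one. The states of $D$ taking the value $\omega$ at $pf$ form a nonempty closed face, which contains a pure state $\varphi$. Replace $p$ by $\bar\omega p$. Then $\varphi(p)=1$, so $\varphi(Q_p)=1$ by Cauchy–Schwarz. Thus $d(\varphi,\varphi_0)<\delta$ and $\varphi\in O(b,\varepsilon)$.

*Step 2: if $\varphi\in\bigcap_mO(b,1/m)$, then $bq_\varphi\in\overline{\mathcal A}$.* Let $p_m$ be corresponding partial isometries, and let $p$ be a weak\* cluster point in $B^{**}$. Then $\|p\|\le1$, $fp=p$, $\varphi(p)=1$ and $bp\in\overline{\mathcal A}$.

If $a\in D$ and $\varphi(a^*a)=0$, then
$$\|ap_m\|^2=\max\{\psi(a^*a):\psi(Q_{p_m})=1\}\longrightarrow0.$$
So $ap=0$. Because $\varphi$ is pure, these elements $a$ are weak\*-dense in $D^{**}(f-q_\varphi)$ [Pe, §3.13]. Hence $p=q_\varphi p$. Also $q_\varphi pq_\varphi=\varphi(p)q_\varphi=q_\varphi$. Since $p$ is a contraction, it follows that $p=q_\varphi$.

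*Step 3: conclusion.* Let $b$ run through a countable dense subset of $B$. Steps 1 and 2 show that $Bq_\varphi\subseteq\overline{\mathcal A}$ for generic $\varphi$. Unitary conjugation is a homeomorphism of the pure state space. So we may choose $\varphi$ with $Buq_\varphi u^*\subseteq\overline{\mathcal A}$ for all $u$ in a countable dense set of unitaries of $D$.

Let $(\pi,H,\xi)$ be the GNS triple of $\varphi$ on $B$. Identify $B(H)$ with the corresponding direct summand of $B^{**}$, so that $q_\varphi=\xi\xi^*$. Put
$$K=\{\eta\in H:\zeta\eta^*\in\overline{\mathcal A}\text{ for all }\zeta\in H\}.$$
This closed subspace contains the vectors $\pi(u)\xi$, and hence $\pi(f)H$. It is invariant under $\pi(\mathcal S)^*$, since $\overline{\mathcal A}$ is an algebra.

Given $0\ne r\in\mathcal S$, choose $t\in s\mathcal S$ with $tr\ne0$. By (P1),
$$K\supseteq\pi(t^*f)H=\pi(P_t)H\supseteq\pi(r)H.$$
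By invariance, $K$ also contains $\pi(r^*r)H=\pi(r^*)H$. As $\mathcal S$ generates $B$, we get $K=H$. Thus $B(H)\subseteq\overline{\mathcal A}$.

By Goldstine's theorem, the unit ball of $\mathcal A$ is weak\*-dense in that of $\overline{\mathcal A}\cong\mathcal A^{**}$. Applying the normal extension of $\pi$ finishes the proof. ∎

**Proof of Theorem C.** Assume 1. The representation in Proposition 6.3 is faithful, and its range contains no nonzero compact operator, since $B$ is simple and purely infinite. The same is true after adjoining the identity. Apply Proposition 6.1, with $\mathcal C$ the unit ball of $\operatorname{span}\mathcal S$. The resulting homomorphism is nonzero on $B$, hence faithful. This proves 3.

Taking $M=B(H)$ shows that 3 implies 2.

Assume 2, and suppose that $s\mathcal St=\{0\}$ with $s,t\ne0$. The representation $\pi$ is faithful. The closed span of $\pi(\mathcal St)H$ is invariant and is annihilated by $\pi(s)$, so it is zero. Then the common kernel of $\pi(\mathcal S)$ is a nontrivial invariant subspace, a contradiction. ∎

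A *free semigroupoid algebra* of a directed graph is the weakly closed algebra generated by a nondegenerate Toeplitz–Cuntz–Krieger family [DDL].

**Corollary 6.4.** *Let $G$ be a countable strongly connected directed graph that has an edge and is not a single cycle. The nonzero selfadjoint free semigroupoid algebras of $G$ are exactly the nonzero properly infinite injective von Neumann algebras.*

*Proof.* The graph algebra $C^*(G)$ is simple and purely infinite [DT]. The partial isometries of finite paths, including vertices, together with $0$, form a path semigroup. Strong connectivity is condition 1 of Theorem C. So all the stated algebras occur.

Conversely, the Toeplitz algebra of $G$ is nuclear, which gives injectivity. Every vertex has two distinct first-return paths, and their partial isometries have orthogonal ranges. So every nonzero vertex projection is properly infinite, and hence so is their sum $1$. ∎

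One vertex with infinitely many loops gives Theorem A for $n=\infty$.

Theorem C applies in the same way to strongly connected higher-rank graphs with simple purely infinite C\*-algebra. It also applies to the $ax+b$ semigroup $\mathbb N\rtimes\mathbb N^\times$ inside Cuntz's simple purely infinite algebra $\mathcal Q_{\mathbb N}$ [Cu2]. There, two isometries have orthogonal ranges if the corresponding residue classes are disjoint, and a common right multiple otherwise.

## 7. Proof of Theorem D

Let $T$ be the centre-valued trace of $\mathcal Q$, and let $z(e)$ be the central support of a projection $e$. Let $c$ be the coupling operator of $\mathcal Q$. It is a positive injective operator affiliated with the centre, normalized so that the scalars on $\mathbb C^m$ have $c=m$. We use its standard properties [Di, Part III, Ch. 6]:

- $c\le1$ if and only if there is a cyclic vector;
- tensoring with $M_k\otimes1_m$, acting on $\mathbb C^k\otimes\mathbb C^m$, multiplies $c$ by $m/k$;
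- restricting to the range of a projection in the commutant does not increase $c$;
- for a projection $e\in\mathcal Q$, the algebra $e\mathcal Qe$ on $eH$ has coupling operator $(c/T(e))e$.

By the first two properties, a bound $c\le\lambda$ with $\lambda$ rational passes to any larger finite algebra on the same space.

Let $s\in\mathcal S$. By the Halmos–Wallen criterion, $P_s\in\mathcal Q'$ [BMPR, Remark 1.2]. So $x\mapsto sxs^*$ is a normal $*$-homomorphism on $\mathcal Q$. It sends $Q_t$ to $Q_{st}$, and therefore maps $\mathcal Q$ into $\mathcal Q$.

For rational $\lambda>0$, let $z_\lambda$ be the spectral projection of $c$ for $(0,\lambda]$, and put $e=sz_\lambda s^*$. The restriction of $\mathcal Q$ to $z_\lambda P_sH$ has coupling operator at most $\lambda$. The map $s$ carries it unitarily onto a unital subalgebra of $e\mathcal Qe$. Hence
$$c\,z(e)\le\lambda T(e).\tag{4}$$
In particular $e\le z_\lambda$. So $z_\lambda H$ is invariant for $\mathcal S$, and by hypothesis it is reducing.

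Consequently $e=Q_sz_\lambda$, and (4) says that $c\le\lambda T(Q_s)$ on $z(Q_s)z_\lambda$. Letting $\lambda$ vary gives $c\le cT(Q_s)$ on $z(Q_s)$. Thus $T(Q_s)=z(Q_s)$, so $Q_s$ is central.

It follows that $\mathcal Q$ is abelian and that $c$ is its multiplicity function, which is finite-valued. The spectral subspaces of $c$ reduce $\mathcal S$, and $\mathcal Q$ has uniform finite multiplicity on each. The theorem quoted in the introduction [BMPR, Theorem 3.14] applies on each of them. A direct sum of partial isometries is a partial isometry, so the result follows. ∎

Neither finiteness assumption can be dropped. In the irreducible counterexample [BMPR, Theorem 3.3], $\mathcal Q$ is abelian. For the semigroup of all isometries of $\ell^2$, we have $\mathcal Q'=\mathbb C1$.
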